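\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\To}{\Rightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\mathrm{cube}}
\newcommand{\sph}{\mathrm{sph}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Critical Fluctuations for Mixed $p$-Spin Glasses and a Multiplicative Chaos over the Stochastic Airy Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the scaling limit of the Gibbs measure of every mixed $p$-spin glass, Ising or spherical, at a nondegenerate continuous phase transition. The result holds throughout the joint critical window in temperature and external field. The limit is an explicit Gaussian multiplicative chaos with a cubic kernel, built over the spectrum of the stochastic Airy operator. It depends on the mixture through a single number $\lam\in[0,1)$. Every such number occurs, and different values give different overlap laws at the critical point. Continuous mean-field spin glass transitions therefore form a one-parameter family of universality classes, with the Sherrington-Kirkpatrick model at the endpoint $\lam=0$.
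\end{abstract}

\section{Introduction}
Let $\Sigma_N$ be either the cube $\{\pm1\}^N$ or the sphere of radius $\sqrt N$ in $\R^N$, with uniform probability measure $d\sigma$. Fix a power series with nonnegative coefficients and radius of convergence larger than one:
\[\xi(q)=\frac{q^2}{2}+\frac{\lam}{3}q^3+\sum_{p\ge4}c_pq^p.\]
Let $A$ be an $N$-by-$N$ GOE matrix with off-diagonal variance $1/N$, and let the $g_{i_1\dots i_p}$ be independent standard Gaussians. With $c_3=\lam/3$, the mixed $p$-spin Hamiltonian is
\[H_N(\sigma)=\frac12\,\sigma\cdot A\sigma+\sum_{p\ge3}\frac{\sqrt{c_p}}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}.\]
Its covariance is $N\xi(R)$, where $R=R(\sigma,\tau)=\sigma\cdot\tau/N$ is the overlap. The Gibbs measure at inverse temperature $\beta$ and external field $h$ is
\[G_N(d\sigma)=Z_N^{-1}\exp\Big(\beta H_N(\sigma)+h\sum_i\sigma_i\Big)d\sigma.\]
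We study $G_N$ and $Z_N$ near $(\beta,h)=(1,0)$, when this is the point of the spin glass transition. With $\gamma$ a standard Gaussian, set
\[\mathcal P(q)=\begin{cases}\E\log\cosh\big(\xi'(q)+\sqrt{\xi'(q)}\,\gamma\big)-\frac12\big((1+q)\xi'(q)-\xi(q)\big)&\text{on the cube},\\[2pt] \frac12\big(\xi(q)+q+\log(1-q)\big)&\text{on the sphere}.\end{cases}\]
The critical inverse temperature never exceeds $1$, and it equals $1$ exactly when $\mathcal P\le0$ on $[0,1]$ (see \cite{JT,TalSph}). This is the case of a continuous transition. Since $\mathcal P(q)=(\lam-1)q^3/6+O(q^4)$, it forces $\lam\le1$. We assume the strict form of these inequalities:
\begin{equation}\lam<1,\qquad \mathcal P(q)<0\ \text{ for } 0<q\le1.\label{cond}\end{equation}
Lemma \ref{cubicok} shows that $\xi(q)=q^2/2+\lam q^3/3$ satisfies (\ref{cond}) on both spaces for every $\lam\in[0,1)$.

For the spherical Sherrington-Kirkpatrick (SK) model, $\xi(q)=q^2/2$, critical regimes are described by the edge of the spectrum of $A$. Following predictions of Fyodorov and Le Doussal \cite{FD}, Kivimae \cite{Kiv} expressed the ground-state fluctuations in a critically scaled field through the stochastic Airy operator of \cite{RRV}. Positive temperatures are treated in \cite{BCLW,BL,LS2}, and the critical temperature in \cite{JKOP,Landon}. These works use exact formulas that require a quadratic Hamiltonian on the sphere. That model has no replica symmetry breaking, which leaves open how much of the Airy picture belongs to spin glasses in general.

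Du and Huang recently answered this for the Ising SK model at $(\beta,h)=(1,0)$. They showed that its partition function is asymptotic to the spherical one \cite{DH1}, and that $N^{1/3}R$ converges to a law given by a pinned Gaussian construction over the Airy$_1$ process \cite{DH2}. See \cite{CLSX} for the free energy in the critical window, and \cite{CLSX,Pei} for other coupling distributions. We know of no corresponding result for a mixed model. A direct extension cannot hold: when $R\asymp N^{-1/3}$, the cubic part of $H_N$ has covariance $\lam NR^3/3$ of order one. In replica field theory $\lam$ appears as the ratio $w_2/w_1$ of two cubic couplings \cite{CFLPRR,GKS}.

We show that the cubic part survives as a Gaussian multiplicative chaos in the sense of Kahane \cite{Kahane}. Let $a=(a_1<a_2<\dots)$ be the Dirichlet spectrum of the stochastic Airy operator $-\frac{d^2}{dt^2}+t+2B_t'$. Put
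\begin{equation}v_i=\frac1{a_i-a_1+1},\qquad \Xi=\lim_{y\to\infty}\Big[\sqrt{y/2}+\sum_{i}\Big(\frac{a_i}{a_i^2+y^2}-v_i\Big)\Big],\label{Xi}\end{equation}
where the limit is in probability. For $b\in\R$, let $\mu_b$ be the law on $\R^\N$, given $a$, of independent centered Gaussians $x_i$ with variances $v_i$, conditioned on
\[\sum_i(x_i^2-v_i)=\Xi+b.\]
This pinned Gaussian measure, of the kind introduced in \cite{DH2}, is defined precisely in Section \ref{prelim}. Now take standard Gaussians $g_i,g_{ijk}$, independent of each other and of $a$. For $\theta\in\R$ and $K\ge1$, write $s_K=\sum_{i\le K}x_i^2$ and define
\begin{equation}M^K(dx)=\exp\Big(\theta\sum_{i\le K}g_ix_i+\sqrt{\frac\lam3}\sum_{i,j,k\le K}g_{ijk}x_ix_jx_k-\frac{\theta^2}{2}s_K-\frac\lam6s_K^3\Big)\mu_b(dx).\label{chaos}\end{equation}
These measures form a martingale in $K$. Since $s_K\to\infty$, the limit could be zero. Our first result rules this out.

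\begin{theorem}\label{thchaos}
Let $b,\theta\in\R$ and $0\le\lam<1$. Then $M^K$ converges weakly a.s. to a measure $M$. Its mass $W$ satisfies $\E W=1$ and $W>0$ a.s. Set $G^{b,\theta,\lam}=M/W$. For independent samples $x,y$ of $G^{b,\theta,\lam}$, the series $x\cdot y=\sum_ix_iy_i$ converges in probability.
\end{theorem}

Let $u_1,u_2,\dots$ be unit eigenvectors of $A$ with independent uniform signs. Write the corresponding eigenvalues, in decreasing order, as $2-N^{-2/3}a_i^N$. We regard measures on $\Sigma_N$ as measures on $\R^\N$ through the coordinates
\[x_i(\sigma)=N^{-1/3}u_i\cdot\sigma\quad(i\le N),\qquad x_i(\sigma)=0\quad(i>N).\]
Let $Z_N^0=\int e^{\beta\sigma\cdot A\sigma/2}d\sigma$ be the partition function of the quadratic part, and set
\[W_N=\frac{Z_N}{Z_N^0}\exp\Big(-\frac N2\big(\beta^2(\xi(1)-\tfrac12)+h^2\big)\Big).\]
We can now state the main theorem.

\begin{theorem}\label{thmain}
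Let $\Sigma_N$ be the cube or the sphere, and assume \textup{(\ref{cond})}. Let $N^{1/3}(\beta_N-1)\to b$ and $N^{1/3}h_N\to\theta$. Then
\[(a^N,W_N,G_N)\To(a,W,G^{b,\theta,\lam})\]
in law. Jointly with this, the random law of $(N^{1/3}R(\sigma^l,\sigma^m))_{l<m}$ under $G_N^{\otimes\infty}$ converges to the random law of $(x^l\cdot x^m)_{l<m}$ under $(G^{b,\theta,\lam})^{\otimes\infty}$. Moreover,
\begin{equation}\frac{\log Z_N-\frac N2\big(\beta_N^2\xi(1)+h_N^2\big)+\frac1{12}\log N}{\sqrt{\frac16\log N}}\To\mathcal N(0,1).\label{clt}\end{equation}
\end{theorem}

The leading fluctuations of the free energy are thus the same for all of these models. The Gibbs measures are not. Our last result gives exact identities for the limiting overlaps, which are the Schwinger-Dyson equations of the cubic replica theory.

\begin{theorem}\label{thloop}
Let $\phi_{lm}=x^l\cdot x^m$ for independent samples $x^l$ of $G^{b,\theta,\lam}$, and let $\E$ average over all randomness. Then $\phi_{12}$ has moments of all orders. For $k\ge2$ and every polynomial $F$ in $(\phi_{lm})_{l<m\le k}$,
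\[\E\Big[F\cdot\Big(\theta^2+2b\phi_{12}+\lam\phi_{12}^2+\sum_{l=3}^k\phi_{1l}\phi_{2l}-k\phi_{1,k+1}\phi_{2,k+1}\Big)+\frac{\partial F}{\partial\phi_{12}}\Big]=0.\]
In particular $\E\phi_{12}^2>0$. For $b=\theta=0$ we have $\lam=2\,\E\phi_{13}\phi_{23}/\E\phi_{12}^2$, so distinct values of $\lam$ give distinct laws for the overlap array.
\end{theorem}

\begin{remark}
Among continuous transitions, \textup{(\ref{cond})} excludes only the boundary cases, where $\lam=1$ or where $\mathcal P$ has a second zero. We prove nothing about these, or about discontinuous transitions.
\end{remark}

The main difficulty is to show that $W_N$ is uniformly integrable for all $\lam<1$. We reduce this to a moment bound on $N^{1/3}R$ under the law of the disorder weighted by $W_N$. An interpolation argument gives that bound up to powers of $\log N$. To remove the logarithms we add one spin at a time. Each new spin changes a moment by several terms of order $1/N$. These cancel exactly, by a finite-$N$ form of the identities in Theorem \ref{thloop}, and the remaining errors are summable in $N$. This step uses the product structure of the cube, while the Airy description comes from the sphere. We pass between the two by viewing the sphere as an average of rotated cubes, an idea taken from \cite{DH1}.

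Section \ref{gauss} contains two general estimates for Gaussian partition functions. In Section \ref{setup} we state three propositions, and in Section \ref{proofs} we deduce Theorems \ref{thchaos} and \ref{thmain} from them. Sections \ref{planted} and \ref{compare} prove the first two propositions. Section \ref{cavity} proves the third, together with Theorem \ref{thloop}. Section \ref{prelim} constructs $\mu_b$ and obtains it as the limit of the spherical SK measure.

\subsection{Notation}
Brackets $\<\cdot\>$ denote averages over independent samples (replicas) from a Gibbs measure. For a partition function $Z$ we write $\hat Z=Z/\E Z$. For two replicas we write $\phi=N^{1/3}R=\sum_ix_i(\sigma)x_i(\tau)$, and split this sum at $i=K$ as $\phi=\phi^{\le K}+\phi^{>K}$. The symbol $O^*(\cdot)$ denotes a bound up to a power of $\log N$. Tensors carry the Hilbert-Schmidt norm, and $\R^\N$ the product topology. All estimates are for $N$ large.

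\section{Two Estimates for Gaussian Partition Functions}\label{gauss}

The first estimate is a lower tail bound. Deriving such bounds from Ehrhard's inequality is an idea of Paouris and Valettas \cite{PV}.

\begin{lem}\label{lower}
Let $\log Z$ be a convex function of a Gaussian vector, with $\E Z<\infty$ and $\P(\hat Z>1/N)\ge c_0>0$. Then, with constants depending only on $c_0$,
\begin{equation}\P(\hat Z\le e^{-s})\le C\exp(-cs^2/\log^2N),\qquad s\ge0.\label{lowertail}\end{equation}
\end{lem}
\begin{proof}
Let $\Phi$ be the Gaussian distribution function. By Ehrhard's inequality \cite{Ehr}, $f(t)=\Phi^{-1}(\P(\log\hat Z\le t))$ is concave. The hypothesis gives $f(-\log N)\le C$, and Markov's inequality gives $f(\log^2N)\ge\log N$. The chord between these points has slope at least $1/(2\log N)$. Hence $f(-s)\le C-(s-\log N)/(2\log N)$ for $s\ge\log N$.
\end{proof}

The second estimate measures the effect of deleting part of the disorder. Let $G^0$ be a probability measure on $\Sigma_N$. Let $U,V$ be independent, continuous, centered Gaussian fields, and let $D(\sigma,\tau)$ be the covariance of $V$. Define
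\[M'=e^{U-\E U^2/2}G^0,\qquad M=e^{V-\E V^2/2}M'.\]
Let $W',W$ be their masses, and let $\<\cdot\>',\<\cdot\>$ refer to the normalized measures.

\begin{lem}\label{delete}
Let $\delta=\E[W\<D^2\>]$. If $|f(\sigma)|\le1$ and $|F(\sigma,\tau)|\le1$, then for an absolute constant $C$,
\[\E|M(f)-M'(f)|\le C\delta^{1/4},\qquad \big|\E[W\<F\>]-\E[W'\<F\>']\big|\le4\delta^{1/2}.\]
\end{lem}
\begin{proof}
Realize $V$ as the value at time $1$ of a Brownian motion with covariance $tD$. This gives a measure-valued martingale $M_t$ from $M'$ to $M$, with mass $W_t$. The kernel $D^2$ is positive semidefinite, so $D(\sigma,\tau)^2=\Psi(\sigma)\cdot\Psi(\tau)$ for a Hilbert-valued map $\Psi$. Thus $W_t\<D^2\>_t=\|M_t(\Psi)\|^2/W_t$ is a convex function of $M_t$, and its expectation is at most $\delta$. As $\E W_t=1$, Cauchy-Schwarz gives
\[\E[W_t\<|D|\>_t]\le\delta^{1/2}.\]
By It\^o's formula, $W_t\<F\>_t$ has drift $W_t\<F(\sigma^1,\sigma^2)(D_{12}-D_{13}-D_{23}+D_{34})\>_t$, where $D_{lm}=D(\sigma^l,\sigma^m)$. This proves the second bound.

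Next, the martingale $Y_t=M_t(2+f)$ satisfies $Y_t\ge W_t$, and its quadratic variation grows at rate at most $9W_t^2\<|D|\>_t$. It\^o's formula for $Y\log Y$ gives $\E[Y_1\log(Y_1/Y_0)]\le\frac92\delta^{1/2}$. Pinsker's inequality yields $\E|Y_1-Y_0|\le C\delta^{1/4}$. Combining this with the case $f=0$ proves the first bound.
\end{proof}

We will apply the lemma conditionally on $A$. By Jensen's inequality the bounds persist after averaging over $A$.

\section{Results on Critical Mixed Models}

\subsection{Models with a Gaussian Field}\label{setup}
It is convenient to replace $h\sum_i\sigma_i$ by $hz\cdot\sigma$, with $z$ an independent standard Gaussian vector. We undo this at the end of Section \ref{proofs}. The exponent in the Gibbs measure is then a centered Gaussian field with covariance
\begin{equation}N\xi_N(R)=\frac N2R^2+\kappa(\phi)+N\zeta(R),\qquad \kappa(t)=\theta^2t+bt^2+\frac\lam3t^3.\label{cov}\end{equation}
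For the models of Theorem \ref{thmain}, $\zeta(R)=\beta_N^2\sum_{p\ge4}c_pR^p$, and the parameters of $\kappa$ are
\[\big(N^{1/3}h_N,\ \tfrac12N^{1/3}(\beta_N^2-1),\ \beta_N^2\lam\big)\to(\theta,b,\lam).\]
We call (\ref{cov}) a \emph{cubic model} if $\zeta=0$. Its parameters range over a fixed compact set $\mathcal K\subset\R^2\times[0,1)$, and estimates for cubic models are uniform on $\mathcal K$. By a \emph{model} we mean either a cubic model or one coming from Theorem \ref{thmain}.

Let $G_N^0$ and $\<\cdot\>^0$ refer to the quadratic part $\beta\sigma\cdot A\sigma/2$, where $\beta^2=1+2bN^{-1/3}$. This is the cubic model with $\theta=\lam=0$. Put $M_N=W_NG_N$. Then $W_N=\hat Z_N/\hat Z_N^0$ and $\E[M_N\,|\,A]=G_N^0$.

\begin{prop}\label{tails}
For every model and all $L\ge\log N$, we have $\E[W_N\<\one_{|\phi|>L}\>]\le e^{-cL^3}$. In particular $\E\<\one_{|\phi|>L}\>^0\le e^{-cL^3}$.
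\end{prop}

\begin{prop}\label{sk}
Let $N^{1/3}(\beta_N-1)\to b$. On both the cube and the sphere, $(a^N,G_N^0)\To(a,\mu_b)$, and $\<(\phi^{>K})^2\>^0\to0$ in probability as $N\to\infty$ and then $K\to\infty$. Moreover, the ratio $X=Z^0_\cube/Z^0_\sph$ is a sum $X'+X''$ of nonnegative functions of $A$ with
\begin{equation}\E(X'-1)^2=O^*(N^{-1/3}),\qquad \E X''\le N^{-10}.\label{ratio}\end{equation}
\end{prop}

\begin{prop}\label{moments}
For cubic models on the cube, $\E[W_N\<\phi^8\>]\le C$.
\end{prop}

We also use a theorem of Landon \cite{Landon} (see also \cite{JKOP}): for any sequence $\beta_N=1+O(N^{-1/3})$,
\begin{equation}\big(\tfrac16\log N\big)^{-1/2}\big(\log\hat Z^0_\sph+\tfrac1{12}\log N\big)\To\mathcal N(0,1).\label{landon}\end{equation}

\subsection{Proof of Theorem \ref{thchaos} and Theorem \ref{thmain}}\label{proofs}
By rotation invariance, the linear and cubic terms of the exponent can be written as $\theta\sum g_ix_i+\sqrt{\lam/3}\sum g_{ijk}x_ix_jx_k$. Here the $g$ are new independent standard Gaussians, independent of $A$, and the parameters are those of (\ref{cov}). Define $M_N^K$ by (\ref{chaos}) with these parameters and with $G_N^0$ in place of $\mu_b$. We claim that for bounded $f:\R^\N\to\R$ and $\eps>0$,
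\begin{equation}\E|M_N(f)-M_N^K(f)|\to0,\qquad \E[W_N\<\one_{|\phi^{>K}|>\eps}\>]\to0.\label{claim}\end{equation}
Here and in the next three steps, $N\to\infty$ first and then $K\to\infty$.

\medskip\noindent\textbf{Step 1: Cubic models on the cube.}
Let $\nu=\E[W_N\<\cdot\>]$, which is a probability measure. For $B=\{|\phi^{>K}|>\eps,\ |\phi|\le L\}$ and $\eta>0$, splitting on $\{W_N\le\eta\}$ gives
\[\nu(B)\le\eta+\eta^{-1}\E[W_N^2\<\one_B\>]\le\eta+\eta^{-1}e^{\theta^2L+\lam L^3/3}\,\E\<\one_B\>^0.\]
By Propositions \ref{sk} and \ref{moments}, $\phi^{>K}\to0$ in $\nu$-probability. Since $\<\phi^8\>=\|\<x^{\otimes8}\>\|^2$, and projection decreases norms, we also have $\nu((\phi^{\le K})^8)\le\nu(\phi^8)\le C$. Therefore
\begin{equation}\nu\big((\phi^{>K})^2\big)\to0,\qquad \nu(D^2)\to0,\qquad\text{where } D=\theta^2\phi^{>K}+\frac\lam3\big(\phi^3-(\phi^{\le K})^3\big).\label{step1}\end{equation}
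The kernel $D$ is the covariance of the terms present in $M_N$ but not in $M_N^K$. Lemma \ref{delete} now gives (\ref{claim}).

\medskip\noindent\textbf{Step 2: Cubic models on the sphere.}
Compose the Hamiltonian with an orthogonal matrix $O$ and restrict it to the cube. The result is a cubic model on the cube, with eigenvectors $O^{T}u_i$. Mark its objects with the subscript $O$. The uniform measure on the sphere is the Haar average of the rotated uniform measures on the cube. So, as measures on $\R^\N$,
\[M_N=\int X_OM_O\,dO,\qquad M_N^K=\int X_OM_O^K\,dO.\]
Given $A$, both $M_O$ and $M_O^K$ have expected mass one. Hence, for $|f|\le1$ and any fixed $O$,
\[\E|M_N(f)-M_N^K(f)|\le\E|M_O(f)-M_O^K(f)|+2\E|X-1|\to0.\]
Next, $W_N\<(\phi^{>K})^2\>^{1/2}$ is the norm of the matrix $(M_N(x_ix_j))_{i,j>K}$. The triangle inequality, Cauchy-Schwarz and $|\phi^{>K}|\le N^{1/3}$ give
\[\E\big[W_N\<(\phi^{>K})^2\>^{1/2}\big]\le\big(\E X'^2\big)^{1/2}\,\nu\big((\phi^{>K})^2\big)^{1/2}+N^{1/3}\E X'',\]
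with $\nu$ as in Step 1. This tends to zero by (\ref{ratio}) and (\ref{step1}). Since $\<\one_{|\phi^{>K}|>\eps}\>\le\eps^{-1}\<(\phi^{>K})^2\>^{1/2}$, we obtain (\ref{claim}).

\medskip\noindent\textbf{Step 3: General mixtures.}
Apply Lemma \ref{delete} with $V$ the sum of the terms of degree at least four. Then $|D|=N|\zeta(R)|\le CN^{-1/3}\phi^4$, so Proposition \ref{tails} gives $\delta=O^*(N^{-2/3})$. Thus (\ref{claim}) follows from the cubic case.

\medskip\noindent\textbf{Step 4: Passing to the limit.}
Given $a$, each $M^K(f)$ with $f\ge0$ is a nonnegative martingale. Doob's inequality, applied to complements of compact sets, shows that $(M^K)$ is a.s. tight. So $M^K$ has an a.s. weak limit $M$.

For fixed $g$, the density in (\ref{chaos}) is continuous in $(x,\theta,\lam)$, and it is bounded by $\exp(\frac12\sum g^2)$, where the sum is over the coefficients that appear. Proposition \ref{sk} therefore gives $(a^N,M_N^K)\To(a,M^K)$, jointly in $K$. Together with (\ref{claim}), this yields $(a^N,M_N)\To(a,M)$.

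By (\ref{claim}) and Fatou's lemma, the masses of the $M^K$ are Cauchy in $L^1$. Hence $\E[W|a]=1$. For every $K$, the measure $M$ is the product of the positive density in (\ref{chaos}) and a measure that does not involve the coefficients with all indices at most $K$. Given $a$, the event $\{W>0\}$ is thus a tail event of positive probability, and it has probability one.

It follows that $(a^N,W_N,G_N)$ converges as stated. As $1/W_N$ is tight, (\ref{claim}) gives
\begin{equation}\lim_{K\to\infty}\limsup_{N\to\infty}\E\<\one_{|\phi^{>K}|>\eps}\>=0.\label{hard}\end{equation}
Letting $N\to\infty$ in $\phi^{\le K'}-\phi^{\le K}$, we see that the partial sums of $x\cdot y$ are Cauchy in probability. Since $\phi^{\le K}$ is continuous, (\ref{hard}) also gives the convergence of the overlap arrays. Cubic models exist for all $(\theta,b,\lam)$ with $\lam<1$, so Theorem \ref{thchaos} is proved.

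\medskip\noindent\textbf{Step 5: The uniform field.}
On the cube, flipping each spin by an independent sign turns the uniform field into independent symmetric fields $\pm h_N$. It does not change the law of $(a^N,W_N,G_N)$. These fields match $h_Nz_i$ in their first three moments. Consider a smooth function, with bounded derivatives, of $\log W_N$ and finitely many Gibbs averages of bounded functions. Its fourth derivative in each field is bounded. Replacing the fields one at a time, conditionally on the couplings, changes its expectation by $O(Nh_N^4)=o(1)$.

On the sphere, rotation invariance lets us take the field vector to be $y=h_N\sqrt Nz/|z|$. Fix $\sigma$. Under the tilted law $z\sim\mathcal N(h_N\sigma,I)$, the variable $(y-h_Nz)\cdot\sigma$ is $O(N^{-1/6})$ in probability. Its exponential has mean $e^{-Nh_N^2/2}\E e^{y\cdot\sigma}\le1$, so it tends to $1$ in $L^1$. The two versions of $M_N$ are therefore close in expected total variation.

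In both cases the convergence in Step 4 and (\ref{hard}) carry over. Finally, (\ref{clt}) follows from (\ref{landon}), (\ref{ratio}) and the tightness of $\log W_N$. \qed

\subsection{Overlaps in the Planted Model}\label{planted}
We first check that cubic models fall under our hypothesis.

\begin{lem}\label{cubicok}
For $0\le\lam<1$, the mixture $\xi(q)=q^2/2+\lam q^3/3$ satisfies \textup{(\ref{cond})}.
\end{lem}
\begin{proof}
On the sphere this follows from the series for $\log(1-q)$. On the cube, let $m(r)=\E\tanh(r+\sqrt r\gamma)$. The law of $r+\sqrt r\gamma$ has density $e^{y-r/2}$ with respect to that of $\sqrt r\gamma$. Together with integration by parts, this gives
\[\mathcal P'(q)=\tfrac12\xi''(q)\big(m(\xi'(q))-q\big),\qquad m'(r)=e^{-r/2}\,\E\sech^3(\sqrt r\gamma)>0.\]
It suffices to prove $m'(r)\le(1+4r)^{-1/2}$, since then $m(q+\lam q^2)<m(q+q^2)\le q$.

Let $\Gamma$ be a Gamma variable of shape $k=9/2$, and put $t=2r/3$ and $u=(1+t\Gamma)^{-1}$. Comparing power series gives $\cosh^2y\ge(1+y^2/3)^3$. Hence $\sech^3y\le\E e^{-\Gamma y^2/3}$, and so $m'(r)^2\le e^{-r}\E u$. Integration by parts gives $\E[(\Gamma-k)u]=-t\,\E[\Gamma u^2]$, that is,
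\[(1-\E u)/t=(k-1)\E u+\E u^2\ge(k+1)\E u-1.\]
Thus $\E u\le\frac{1+2r/3}{1+11r/3}\le\frac{1+r}{1+4r}$, which proves the bound on $m'$.
\end{proof}

The next lemma bounds the Franz-Parisi potential by Guerra's interpolation \cite{Guerra}. This approach to planted models is used in \cite{EKJ}. We apply it to a fractional moment.

\begin{lem}\label{fp}
For every model and all $L\ge\log N$, we have $\E[\hat Z_N\<\one_{|\phi|>L}\>]\le e^{-cL^3}$.
\end{lem}
\begin{proof}
We may assume $L\le N^{1/3}$. Let $H$ have covariance (\ref{cov}), write $\bar\tau=N^{-1}\sum_i\tau_i$, and for $I\subset[0,1]$ set
\[Z^*(I)=e^{-N\xi_N(1)/2}\int_{|\bar\tau|\in I}e^{H(\tau)+N\xi_N(\bar\tau)}d\tau.\]
By symmetry we may put the first replica at $(1,\dots,1)$. A Gaussian shift then shows that the quantity to be bounded is $\E[Z^*(I_L)/Z^*([0,1])]$, where $I_L=(LN^{-1/3},1]$. The same shift gives $\P(Z^*([0,1])\le\eta)=\E[\hat Z_N\one_{\hat Z_N\le\eta}]\le\eta$. It is therefore enough to show that
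\begin{equation}\P\big(Z^*(I_L)>e^{-cL^3}\big)\le e^{-cL^3}.\label{goal}\end{equation}
As $\xi_N(\bar\tau)\le\xi_N(|\bar\tau|)$, for every $r\ge0$ we have
\begin{equation}Z^*([q-\eta,q+\eta])\le e^{N(\xi_N(q)-rq+C(1+r)\eta)}\sum_\pm\int e^{H(\tau)-N\xi_N(1)/2\pm Nr\bar\tau}d\tau.\label{slice}\end{equation}
The two integrals have the same law. Call the one with the plus sign $J_r$.

\emph{Small overlaps.} Let $LN^{-1/3}\le q\le q_0$, $\eta=1/N$ and $0<\alpha<1$. Define
\[\xi_\circ(R)=\frac{\beta^2}2R^2+\frac\lam3R^3,\qquad r=\xi_\circ'(q),\qquad \vartheta=rq-\xi_\circ(q).\]
By Jensen's inequality, replacing $\xi_N$ by $\xi_\circ$ in $J_r$ increases $\E J_r^\alpha$. For all $R\in[-1,1]$,
\[\xi_\circ(R)+\vartheta-rR=(R-q)^2\Big(\frac{\beta^2}{2}+\frac\lam3(R+2q)\Big)\ge0.\]
By Kahane's inequality \cite{Kahane}, the expectation of a concave function of $\int e^{U-\E U^2/2}$ decreases when the covariance of $U$ increases pointwise. We apply it to the covariances $N(\xi_\circ(R)+\vartheta)$ and $NrR$. The constant $N\vartheta$ contributes a factor $e^{-\alpha(1-\alpha)N\vartheta/2}$, so
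\[\E J_r^\alpha\le e^{\alpha N((1-\alpha)\vartheta-r)/2}\,\E\Big(\int e^{y\cdot\tau}d\tau\Big)^\alpha,\qquad y_i=r+\sqrt r z_i.\]
We have $\int e^{y\cdot\tau}d\tau\le C\sqrt N\prod_ie^{\ell(y_i)}$, where
\[\ell(y)=\log\cosh y\ \text{ on the cube},\qquad \ell(y)=\frac{y^2}{2(1+r)}+\frac{r-\log(1+r)}2\ \text{ on the sphere}.\]
For the sphere, take a standard Gaussian vector $w$. The quantity $\E[e^{y\cdot w}\one_{N\le|w|^2\le N+1}]$ is at least $cN^{-1/2}\int e^{y\cdot\tau}d\tau$ and at most $\E e^{y\cdot w+r(N+1-|w|^2)/2}$, which gives the claim. In both cases Taylor expansion yields
\[\frac1\alpha\log\E e^{\alpha\ell(y_1)}=\frac r2+\frac{(1+\alpha)r^2}{4}-\frac{r^3}6+O(\alpha r^3+r^4).\]
Now $r=\beta^2q+\lam q^2$, $\vartheta=\beta^2q^2/2+2\lam q^3/3$, and $\xi_N(q)-\xi_\circ(q)=O(N^{-2/3}q+q^4)$. Collecting terms, and using $N^{-1/3}\le q/\log N$,
\[\frac1{\alpha N}\log\E Z^*([q-\eta,q+\eta])^\alpha\le q^3\Big(\frac{\lam-1}{6}+C\alpha+Cq+\frac C{\log N}\Big)+\frac{C\log N}{\alpha N}.\]
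Fix $\alpha$ and $q_0$ small. The right side is then at most $-cq^3$. Markov's inequality and a sum over at most $N$ values of $q$ give (\ref{goal}) for $I_L\cap[0,q_0]$.

\emph{Large overlaps.} The Parisi formula \cite{Chen,Pan,TalSph} contains the replica-symmetric bound. It states that, for any $p\in[0,1)$, the limiting free energy of a mixture $\xi$ in a field $r$ is at most
\begin{align*}&\E\log\cosh\big(r+\sqrt{\xi'(p)}\gamma\big)+\tfrac12\big(\xi(1)-\xi(p)-(1-p)\xi'(p)\big)&&\text{on the cube},\\ &\tfrac12\big(r^2(1-p)+\tfrac p{1-p}+\log(1-p)+\xi(1)-\xi(p)\big)&&\text{on the sphere}.\end{align*}
Take $r=\xi'(p)$ on the cube and $r=p/(1-p)$ on the sphere. With $p=q$, the exponential rate in (\ref{slice}) is at most $\mathcal P(q)+C(1+r)\eta$. This is negative for small $\eta$, by (\ref{cond}) or Lemma \ref{cubicok}. For $q=1$, taking $p$ close to $1$ also gives a negative rate. Cover $[q_0,1]$ by finitely many such intervals. Gaussian concentration gives $Z^*([q_0,1])\le e^{-cN}$ outside probability $e^{-cN}$. The bound is uniform on $\mathcal K$ by compactness, because the mean free energy is continuous in the mixture, uniformly in $N$.
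\end{proof}

We use Lemma \ref{fp} in the following form. Suppose that $T$ is a conditional expectation of $\hat Z_N$ and obeys the lower tail bound (\ref{lowertail}). Splitting on $\{T\le e^{-cL^3/2}\}$, we obtain
\begin{equation}\E\Big[\frac{\hat Z_N}{T}\<\one_{|\phi|>L}\>\Big]\le\P(T\le e^{-cL^3/2})+e^{-cL^3/2}\le e^{-c'L^3},\qquad L\ge\log N.\label{transfer}\end{equation}

\subsection{Proof of Proposition \ref{tails} and Proposition \ref{sk}}\label{compare}
We begin with (\ref{ratio}). Comparisons of this type were proved in \cite{DH1} for $\beta=1$ and in \cite{CLSX} in the critical window. Lemma \ref{fp} allows a short proof of the version we need.

By (\ref{landon}) and Lemma \ref{lower}, $\hat Z^0_\sph$ obeys (\ref{lowertail}). It is the conditional expectation of $\hat Z^0_\cube$ given the spectrum of $A$. Let $\mathcal G$ be the event that $\<\one_{|\phi|>\log N}\>^0_\cube\le1/N$. Put $X'=X\one_{\mathcal G}$ and $X''=X-X'$. Then (\ref{transfer}) gives $\E X''\le N^{-10}$, and hence $\E X'\ge1-N^{-10}$.

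Let $j(q)$ be the average of $e^{\beta(\sigma\cdot A\sigma+\tau\cdot A\tau)/2}$ over pairs on the sphere with overlap $q$. For a uniform orthonormal pair $(u,w)$,
\[j(q)=\E_{u,w}\exp\Big(\frac{\beta N}{2}\big((1+q)\,u\cdot Au+(1-q)\,w\cdot Aw\big)\Big).\]
Thus $j$ is even and convex, and so nondecreasing in $|q|$. Let $\pi$ be the mass function of the overlap of two uniform points of the cube, and let $\rho$ be its density for the sphere. Both $\frac N2\pi(q)$ and $\rho(q)$ equal $\sqrt{N}e^{-Nq^2/2}$ times a common constant, up to a factor $1+O^*(N^{-1/3})$, when $|q|=O^*(N^{-1/3})$.

Assign to each lattice point $q\neq0$ the adjacent interval of length $2/N$ on the side away from the origin. If $0$ is a lattice point, assign to it $[-1/N,1/N]$. These intervals do not overlap, and $j\ge j(q)$ on the interval assigned to $q$. Therefore
\[\E\big[X^2\<\one_{|\phi|\le\log N}\>^0_\cube\,\big|\,a^N\big]=\frac{\sum_{N^{1/3}|q|\le\log N}\pi(q)j(q)}{\int\rho(q)j(q)dq}\le1+O^*(N^{-1/3}).\]
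So $\E X'^2\le1+O^*(N^{-1/3})$, which proves (\ref{ratio}).

\begin{proof}[Proof of Proposition \ref{tails}]
By (\ref{landon}), (\ref{ratio}) and Lemma \ref{lower}, $\hat Z_N^0$ obeys (\ref{lowertail}) on both spaces. Apply (\ref{transfer}) with $T=\E[\hat Z_N|A]=\hat Z_N^0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sk}]
The sphere is treated in Proposition \ref{sphere}. We transfer that result to the cube by differentiating (\ref{ratio}) in the disorder.

Let $\Delta=\log X=\log\hat Z^0_\cube-\log\hat Z^0_\sph$. Markov's inequality and (\ref{lowertail}) give $\|\Delta\|_{L^4}=O(\log N)$. By (\ref{ratio}), $\P(|\Delta|>N^{-1/12})=O^*(N^{-1/12})$. Hence $\|\Delta\|_{L^2}\le N^{-c}$.

Write $\sigma\cdot A\sigma/2=(2N)^{-1/2}\sum_{i,j}g_{ij}\sigma_i\sigma_j$, and let $\nabla$ be the gradient in $(g_{ij})$. On either space,
\[\nabla^k\log Z^0=(\beta^2N^{1/3}/2)^{k/2}\,\mathsf c_k,\]
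where $\mathsf c_k$ is the $k$-th cumulant tensor of $N^{-2/3}\sigma\otimes\sigma$ under $G_N^0$. The corresponding moment tensors satisfy $\|\mathsf m_k\|^2=\<\phi^{2k}\>^0$. By Proposition \ref{tails}, all moments of $\|\mathsf m_k\|$ and $\|\mathsf c_k\|$ are $O^*(1)$.

Let $\Delta=\sum_n\Delta_n$ be the Hermite decomposition, so that
\[\|\nabla^k\Delta\|_{L^2}^2=\sum_nn(n-1)\cdots(n-k+1)\|\Delta_n\|_{L^2}^2.\]
By Cauchy-Schwarz,
\[\|\nabla^k\Delta\|_{L^2}^2\le C_k\|\Delta\|_{L^2}\big(\|\Delta\|_{L^2}+\|\nabla^{2k}\Delta\|_{L^2}\big)=O^*(N^{k/3-c}).\]
This says that $\E\|\mathsf c_k^\cube-\mathsf c_k^\sph\|^2=O^*(N^{-c})$. Moments are polynomials in cumulants, so $\|\mathsf m_k^\cube-\mathsf m_k^\sph\|\to0$ in probability for every $k$.

Now express these tensors in the basis $(u_i)$. Both Gibbs measures are even, so all joint moments of $x_1,\dots,x_K$ have the same limits on the two spaces. The marginals of $\mu_b$ have bounded densities with respect to Gaussians, and so are determined by their moments. This gives $(a^N,G_N^0)\To(a,\mu_b)$ on the cube. Finally, $\<(\phi^{>K})^2\>^0$ is the squared norm of a block of $\mathsf m_1$, so its smallness transfers too.
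\end{proof}

\subsection{Proof of Proposition \ref{moments} and Theorem \ref{thloop}}\label{cavity}
We work with a cubic model on the cube, and keep $\kappa$ fixed as $N$ varies. The expansions below use the cavity method in the form developed by Talagrand \cite{TalBook}.

Replicas now have two types. Those of type $0$ are sampled from $G_N^0$, and those of type $1$ from $G_N$. For $n\in\{0,1\}$ let
\[\nu_N(F)=\E[W_N^n\<F\>].\]
With $S=\sigma^l\cdot\sigma^m$, the covariance between the Hamiltonians of replicas $l$ and $m$ is
\[\frac{S^2}{2N}+\kappa_{lm}(N^{-2/3}S).\]
Here $\kappa_{lm}=\kappa$ if both replicas have type $1$, and $\kappa_{lm}(t)=bt^2$ otherwise.

Put $n_1=n$ and $n_0=-n$. Inside $\nu_N$, a sum over a replica index is interpreted as follows. The index takes each value already present with weight one. It also takes one new value of each type $j$, with weight $n_j$ minus the number of replicas of type $j$ already present. Multiple sums are evaluated successively, and $\sum_{l<m}$ means $\frac12\sum_{l\ne m}$.

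The result is a polynomial in the formal weights $(n_0,n_1)$. For large positive integers it agrees, by exchangeability, with the ordinary sum over $n_0+n_1$ replicas. Any algebraic identity between ordinary sums therefore remains valid. Since $n_0+n_1=0$, we have $\sum_{l<m}1=0$.

\begin{lem}\label{addspin}
Suppose that $\nu_N(|\phi_{lm}|>\log N)\le e^{-c\log^3N}$ for all types of pairs that occur. Let $F$ be a polynomial in the rescaled overlaps, and write $\partial_{lm}=\partial/\partial\phi_{lm}$. Then
\begin{gather}\nu_N\Big(F\cdot\Big(\kappa_{lm}'(\phi_{lm})+\sum_{k\ne l,m}\phi_{lk}\phi_{km}\Big)+\partial_{lm}F\Big)=O^*(N^{-1/3}),\label{sd}\\ \nu_{N+1}(F)-\nu_N(F)=O^*(N^{-4/3}).\label{increment}\end{gather}
In \textup{(\ref{increment})}, each system uses its own rescaled overlaps.
\end{lem}
\begin{proof}
Write a configuration of $N+1$ spins as $(\sigma,\epsilon)$. Let $R,\phi$ refer to the first $N$ spins, and $R^+,\phi^+$ to all $N+1$ spins. Then
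\[\phi^+_{lm}=\phi_{lm}+N^{-2/3}\epsilon_l\epsilon_m-\frac{2\phi_{lm}}{3N}+O^*(N^{-5/3}).\]
Here and below, pointwise errors are stated on the event that all overlaps involved satisfy $|\phi|\le\log N$. The complement is negligible, since every quantity is polynomially bounded in $N$.

Interpolate the covariances linearly, from the $N$-spin system with a free extra spin at $t=0$ to the $(N+1)$-spin system at $t=1$. Define $\nu^t$ accordingly, with $W$ the ratio of the normalized partition functions. The covariance increment $U_{lm}$ is uniformly bounded, and
\begin{gather*}U_{lm}=Q_{lm}\epsilon_l\epsilon_m-\frac{R_{lm}^2}{2}-\frac{2}{3N}\phi_{lm}\kappa_{lm}'(\phi_{lm})+\frac1{2N}+O^*(N^{-4/3}),\\ Q_{lm}=R_{lm}+N^{-2/3}\kappa_{lm}'(\phi_{lm}).\end{gather*}
For any function $f$ of finitely many replicas, Gaussian integration by parts gives
\[\frac d{dt}\nu^t(f)=\nu^t\Big(f\sum_{l<m}U_{lm}\Big).\]
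The diagonal terms are constants, and they cancel against the normalization of $W$. For $f\ge0$, Gronwall's lemma gives $\nu^t(f)\le C\nu^0(f)$, with $C$ depending on the number of replicas. Hence, if $f=O^*(1)$, Taylor's formula shows that
\[\nu^1(f)=\sum_{j=0}^{d}\frac1{j!}\nu^0\Big(f\Big(\sum_{l<m}U_{lm}\Big)^j\Big)+O^*(N^{-(d+1)/3}).\]
Under $\nu^0$ the $\epsilon_l$ are independent uniform signs, independent of everything else. We will average over them using
\begin{align*}\E_\epsilon\,e^{\sum Q_{lm}\epsilon_l\epsilon_m}&=1+\frac12\sum_{l<m}Q_{lm}^2+\sum_{k<l<m}Q_{kl}Q_{lm}Q_{km}+O(Q^4),\\ \E_\epsilon\,\epsilon_l\epsilon_me^{\sum Q_{l'm'}\epsilon_{l'}\epsilon_{m'}}&=Q_{lm}+\sum_{k\ne l,m}Q_{lk}Q_{km}+O(Q^3),\end{align*}
read as identities between Taylor coefficients.

By symmetry among sites, $\nu^1(F(\phi^+)R^+_{lm})=\nu^1(F(\phi^+)\epsilon_l\epsilon_m)$. Expand with $d=2$. The left side is $\nu_N(FR_{lm})+O^*(N^{-1})$. The right side is
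\[\nu_N\Big(F\cdot\Big(Q_{lm}+\sum_{k\ne l,m}R_{lk}R_{km}\Big)+N^{-2/3}\partial_{lm}F\Big)+O^*(N^{-1}).\]
The terms $\nu_N(FR_{lm})$ cancel, and multiplying by $N^{2/3}$ gives (\ref{sd}).

Next expand $\nu^1(F(\phi^+))$ with $d=3$. The constant $1/(2N)$ drops out of $\sum U_{lm}$. We have
\[\tfrac12Q_{lm}^2-\tfrac12R_{lm}^2=N^{-1}\phi_{lm}\kappa_{lm}'(\phi_{lm})+O^*(N^{-4/3}),\]
and the term $N^{-2/3}\epsilon_l\epsilon_m\partial_{lm}F$ contributes $N^{-1}\phi_{lm}\partial_{lm}F+O^*(N^{-4/3})$. Each of these combines with a like term of coefficient $-2/(3N)$. Up to $O^*(N^{-4/3})$, the difference $\nu_{N+1}(F)-\nu_N(F)$ is therefore
\[\frac1{3N}\nu_N\Big(F\sum_{l<m}\phi_{lm}\kappa_{lm}'(\phi_{lm})+3F\sum_{k<l<m}\phi_{kl}\phi_{lm}\phi_{km}+\sum_{l<m}\phi_{lm}\partial_{lm}F\Big).\]
Now apply (\ref{sd}) to the polynomial $F\phi_{lm}$ and sum over $l<m$. Each triangle is counted three times, and $\sum_{l<m}F=0$. The result is exactly the expectation above, which is thus $O^*(N^{-1/3})$. This proves (\ref{increment}).
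\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Take $n=1$. Since $\E[M_N|A]=G_N^0$, a pair containing a replica of type $0$ has the law $\E\<\cdot\>^0$. So Proposition \ref{tails} verifies the hypothesis of Lemma \ref{addspin} for all types. Apply (\ref{increment}) to $F=\phi_{12}^8$, with both replicas of type $1$, and sum over $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thloop}]
Take $n=0$, so that only replicas of type $1$ occur. Section \ref{proofs} shows that $\log W_N$ is tight for the cubic model with parameters $(\theta,b,\lam)$. With (\ref{landon}) and (\ref{ratio}), this gives $\P(\hat Z_N>1/N)\to1$. Lemma \ref{lower} and (\ref{transfer}) with $T=\hat Z_N$ then verify the hypothesis of Lemma \ref{addspin}.

By (\ref{increment}), every moment $\E\<\phi^{2k}\>$ is bounded. We may therefore pass to the limit in (\ref{sd}), which gives the stated identity. The choice $F=\phi_{12}$ shows that $\phi_{12}$ is not a.s. zero. The choice $F=1$, $k=2$ gives the formula for $\lam$.
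\end{proof}

\section{Preliminaries on the Pinned Gaussian Measure}\label{prelim}
Here we construct $\mu_b$ and prove the spherical case of Proposition \ref{sk}. This material is close to \cite{DH2}, and a renormalized sum like $\Xi$ appears already in \cite{LS1}. We give proofs because we need the measure itself, for every $b$.

\subsection{The Renormalized Trace}
We use two facts about the GOE. First, $(a_i^N)_{i\le K}\To(a_i)_{i\le K}$ for each $K$, and $a_i\to\infty$ a.s. \cite{RRV}. Second, by the optimal local law of \cite{BMP}, the empirical Stieltjes transform of $A$ at $2+\mathrm i\eta$ differs from the semicircular one by $O(1/(N\eta))$ in $L^2$. At $\eta=yN^{-2/3}$, with $y\ge1$ fixed, this reads
\begin{equation}\limsup_{N\to\infty}\E\Big|\sum_i\frac1{a_i^N+\mathrm iy}-N^{1/3}+\sqrt{\mathrm iy}\Big|^2\le\frac C{y^2}.\label{local}\end{equation}
Define $v_i^N=(a_i^N-a_1^N+1)^{-1}$ for $i\le N$ and $v_i^N=0$ for $i>N$. Let $\Xi_N=N^{1/3}-\sum_iv_i^N$.

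\begin{lem}\label{trace}
The limit \textup{(\ref{Xi})} exists, and $(a^N,v^N,\Xi_N)\To(a,v,\Xi)$, with $v^N$ converging in $\ell^2$. Moreover $\sum_iv_i=\infty$ a.s.
\end{lem}
\begin{proof}
The imaginary part of (\ref{local}) gives
\[\limsup_{N\to\infty}\E\sum_{i:\,a_i^N>y}(a_i^N)^{-2}\le Cy^{-1/2}.\]
So any sum over $i$ of continuous terms of size $O((a_i^N)^{-2})$ converges jointly with $a^N$. This gives $v^N\To v$ in $\ell^2$. It also shows that the bracket in (\ref{Xi}), formed from $a^N$, converges for each $y$.

By the real part of (\ref{local}), that bracket is asymptotically within $C/y$ of $\Xi_N$ in $L^2$. Hence the limiting brackets are Cauchy in probability as $y\to\infty$, and $\Xi_N\To\Xi$ jointly. On the event $\sum_iv_i<\infty$ the bracket would tend to infinity, so this event is null.
\end{proof}

\subsection{Definition of $\mu_b$ and Convergence of the Spherical Measure}
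Fix $a$, and let the $x_i$ be independent $\mathcal N(0,v_i)$ variables. The series $S_K=\sum_{i>K}(x_i^2-v_i)$ converges, since $v\in\ell^2$. Its characteristic function has modulus $\prod_{i>K}(1+4t^2v_i^2)^{-1/4}$. The product of any three of these factors is integrable, so $S_K$ has a bounded continuous density $f_K$.

Since $\sum_iv_i=\infty$, the variable $S_1$ is unbounded below. As $x_1^2-v_1$ has a positive density on $(-v_1,\infty)$, it follows that $f_0>0$ everywhere. We define $\mu_b$ by giving its marginal on the first $K$ coordinates the density
\begin{equation}\frac{f_K\big(\Xi+b-\sum_{i\le K}(x_i^2-v_i)\big)}{f_0(\Xi+b)}\label{pinned}\end{equation}
with respect to $\bigotimes_{i\le K}\mathcal N(0,v_i)$. These marginals are consistent.

\begin{prop}\label{sphere}
Let $\Sigma_N$ be the sphere and $N^{1/3}(\beta_N-1)\to b$. Then $(a^N,G_N^0)\To(a,\mu_b)$, jointly with all moments of the finite-dimensional marginals. Moreover $\<(\phi^{>K})^2\>^0\to0$ in probability as $N\to\infty$ and then $K\to\infty$.
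\end{prop}
\begin{proof}
In the coordinates $x$, the measure $G_N^0$ has density proportional to $\exp(-\frac{\beta_N}2\sum_ix_i^2/v_i^N)$ on the sphere $\sum_ix_i^2=N^{1/3}$. Thus $\tilde x=\sqrt{\beta_N}\,x$ consists of independent $\mathcal N(0,v_i^N)$ variables conditioned on
\[\sum_i(\tilde x_i^2-v_i^N)=\Xi_N+N^{1/3}(\beta_N-1).\]
Its marginals are given by the finite-$N$ version of (\ref{pinned}), with densities $f_K^N$.

By Skorokhod's theorem, we may assume that the convergence in Lemma \ref{trace} holds a.s. The characteristic functions then converge pointwise, with an integrable majorant, so $f_K^N\to f_K$ uniformly. Since $f_0(\Xi+b)>0$, the marginals converge, together with their moments.

The density of $\sum_{j\ne i}(\tilde x_j^2-v_j^N)$ before conditioning is bounded uniformly in $i$ and $N$, as one sees by keeping three of the first four factors. Hence $\<x_i^2\>^0\le Cv_i^N$, with an a.s. finite constant $C$. Also $\<x_ix_j\>^0=0$ for $i\ne j$. Therefore
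\[\<(\phi^{>K})^2\>^0=\sum_{i>K}\big(\<x_i^2\>^0\big)^2\le C^2\sum_{i>K}(v_i^N)^2,\]
and the last claim follows from the convergence of $v^N$ in $\ell^2$.
\end{proof}

\end{document}
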